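\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Mod}{Mod}
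\DeclareMathOperator{\capa}{cap}

\title{Hyperbolic groups with a parabolic quasi-action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a non-elementary hyperbolic group is quasi-isometric to a geodesic space with one parabolic isometry. We prove that its boundary is a homology manifold with the homotopy type of a sphere, and that the group is virtually a rank-one lattice if and only if the boundary attains its conformal dimension. We deduce that the horoball rigidity theorem of Groves--Stark--Walsh--Whyte holds for a large class of horoballs whose base has no cocompact group action.
\end{abstract}

\maketitle

\section{Introduction}

A uniform lattice in a rank-one simple Lie group has no parabolic elements, but it is quasi-isometric to a symmetric space that has many. One may ask whether parabolic behavior occurs in the quasi-isometry class of any other hyperbolic group. Groves--Stark--Walsh--Whyte \cite[Theorem 1.1]{GSWW} showed that an entire cusp cannot occur: a finitely generated group quasi-isometric to a space with a horoball over an infinite finitely generated group $P$ is virtually a uniform rank-one lattice. In their setting $P$ acts cocompactly on horospheres and determines the geometry of the horoball.

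We study what can be said when only one parabolic isometry is given, and nothing is assumed about the space transverse to its orbits. A quasi-action on a hyperbolic group $\Gamma$ is {\it parabolic} if its orbits are unbounded and accumulate at exactly one point of $\p\Gamma$. For instance, a parabolic isometry of a geodesic space quasi-isometric to $\Gamma$ gives a parabolic quasi-action of $\Z$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a non-elementary hyperbolic group, and let $n$ be the topological dimension of $\p\Gamma$. Suppose that $\Z$, or any other finitely generated group, has a parabolic quasi-action on $\Gamma$. Then:
\begin{enumerate}
\item $\p\Gamma$ is a Euclidean neighborhood retract and a homology $n$-manifold, it is homotopy equivalent to $S^n$, and it is homeomorphic to $S^n$ if $n\le 2$;
\item the quasi-isometries of $\Gamma$ act transitively on $\p\Gamma$; and
\item $\Gamma$ acts geometrically on a rank-one symmetric space if and only if the Ahlfors regular conformal dimension of $\p\Gamma$ is attained.
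\end{enumerate}
\end{thm}

For many horoballs we can verify that the conformal dimension is attained. Say that a metric space $Y$ is {\it ruled by orbits} if there is a constant $C$ so that every $y\in Y$ is the initial point of a $(C,C)$-quasi-geodesic ray contained in the orbit $\Isom(Y)y$.

\begin{thm}\label{thm:horoball}
Let $Y$ be a proper length space that is ruled by orbits. If a finitely generated group $\Gamma$ is quasi-isometric to a space with a horoball over $Y$, then $\Gamma$ acts geometrically on a rank-one symmetric space.
\end{thm}

An unbounded proper length space $Y_0$ with a cocompact isometry group is ruled by orbits, and this case of Theorem~\ref{thm:horoball} is the result of \cite{GSWW} quoted above. The theorem also applies to $Y_0\times Y_1$, and in particular to $\R\times Y_1$, where $Y_1$ is an arbitrary proper length space.

The earlier results that we know of either concern trees or place the parabolic element in a large group. Manning \cite{Manning} proved that $\Z$ has no parabolic quasi-action on a tree. Caprace--Cornulier--Monod--Tessera \cite[Theorem E]{CCMT} treat cusp-uniform subgroups of cocompact isometry groups. Margolis \cite{Margolis} proved that a cobounded quasi-action on $\Gamma$ with no fixed point in $\p\Gamma$ is quasi-conjugate to an isometric action on a rank-one symmetric space or on a locally finite graph. Those results concern a single uniform group. In Theorem~\ref{thm:main}, the group generated by $\Gamma$ and the parabolic need not be uniformly quasi-isometric. Finite generation cannot be dropped, as the stabilizer of a horosphere in a regular tree shows.

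We expect that the hypothesis of Theorem~\ref{thm:main} always forces $\Gamma$ to be virtually a rank-one lattice, but we have not proved this. The case left open is that of a group whose boundary satisfies (1) and (2), has dimension $n\ge 3$, and does not attain its conformal dimension.

\subsection{Consequences for group boundaries}

In low dimensions no assumption on conformal dimension is needed. The next statement follows from Theorem~\ref{thm:main}(1), the convergence group theorem \cite{Tukia88,Gabai,CJ}, and the recent proof of Cannon's conjecture \cite{Cannon}. The last of these is a preprint, and nothing else in this paper depends on it.

\begin{corollary}
Let $\Gamma$ be a non-elementary hyperbolic group with $\dim\p\Gamma\le2$. Then $\Z$ has a parabolic quasi-action on $\Gamma$ if and only if $\Gamma$ acts geometrically on $\Hy^2$ or $\Hy^3$.
\end{corollary}

By Bestvina--Mess \cite{BM}, a torsion-free hyperbolic group whose boundary has the integral \v{C}ech cohomology of a sphere is a Poincar\'e duality group. This gives the following.

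\begin{corollary}
Let $\Gamma$ be a non-elementary torsion-free hyperbolic group that is not a Poincar\'e duality group. If a group acts geometrically finitely, with any limit set, on a proper geodesic space quasi-isometric to $\Gamma$, then it has no infinite finitely generated parabolic subgroup.
\end{corollary}

\begin{example}[Carpets and Menger curves]
It is shown in \cite{GSWW} that a Sierpi\'nski carpet boundary of a hyperbolic group is not quasisymmetric to the boundary of a cusped space. By Theorem~\ref{thm:main}, if $\p\Gamma$ is a carpet or a Menger curve, then no geodesic space quasi-isometric to $\Gamma$ has even one parabolic isometry.
\end{example}

\subsection{Method of proof}

As in \cite{GSWW}, we use $\Gamma$ to travel towards the parabolic point and pass to a limit. In that paper the limit is a Heintze group, to which the theorem of Dymarz--Fisher--Xie \cite{DFX} applies. Here the limit gives only a uniformly quasi-M\"obius flow on $\p\Gamma$, all of whose orbits converge to one point (Section~\ref{sec:flows}).

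In Section~\ref{sec:topology} we use the conjugates of this flow to contract subsets of $\p\Gamma$, and a dimension argument shows that the flow and $\Gamma$ generate a transitive group. In Section~\ref{sec:conformal} we assume that the conformal dimension is attained. Then $\Gamma$ preserves a measurable conformal structure, an idea of Sullivan and Tukia \cite{Tukia86} whose extension to Loewner boundaries is described by Kleiner \cite{Kleiner}. For small times the flow is nearly conformal on most of the boundary, and a second limit produces a non-trivial connected set of conformal maps. In Section~\ref{sec:horoballs} we show that the conformal dimension is attained in the situation of Theorem~\ref{thm:horoball}.

\section{Preliminaries}

\subsection{Quasi-M\"obius maps and quasi-actions}

Until Section~\ref{sec:horoballs}, $\Gamma$ is a non-elementary hyperbolic group, $Z=\p\Gamma$, and $n=\dim Z<\infty$. The group $\Homeo(Z)$ has the topology of uniform convergence. If $B=B(x,r)$ is an open ball, then $\lambda B=B(x,\lambda r)$.

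Let $\eta$ and $\theta$ be homeomorphisms of $[0,\infty)$. An embedding $g$ is {\it $\eta$-quasisymmetric} if it takes each ratio $t=d(x,y)/d(x,z)$ to a ratio at most $\eta(t)$. It is {\it $\theta$-quasi-M\"obius} if it takes each cross-ratio
\[ t=[x,y,z,w]=\frac{d(x,z)\,d(y,w)}{d(x,w)\,d(y,z)} \]
to a cross-ratio at most $\theta(t)$. A family of maps is {\it uniformly} quasisymmetric or quasi-M\"obius if one function serves for all of them. A quasi-M\"obius map between bounded spaces is quasisymmetric. A metric on $Z$ is {\it admissible} if it is quasisymmetrically equivalent to a visual metric, and $d$ always denotes such a metric on $Z$.

We use the following standard facts; see \cite{BS,BK02,Heinonen}. The action of $\Gamma$ on $Z$ is minimal and uniformly quasi-M\"obius, and it is properly discontinuous and cocompact on distinct triples. Every sequence of $\theta$-quasi-M\"obius homeomorphisms of $Z$ has a subsequence $(g_j)$ that either converges to a $\theta$-quasi-M\"obius homeomorphism or {\it collapses}. The latter means that there are points $\alpha,\beta$ with $g_j\to\alpha$ locally uniformly off $\beta$ and $g_j^{-1}\to\beta$ locally uniformly off $\alpha$.

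\begin{defn}[Parabolic groups and flows]
A uniformly quasi-M\"obius group $P\le\Homeo(Z)$ is {\it parabolic at $\xi$} if it fixes $\xi$, contains a collapsing sequence, and every collapsing sequence in $P$ has $\alpha=\beta=\xi$. A {\it parabolic flow} is a continuous, uniformly quasi-M\"obius action $(\phi_t)_{t\in\R}$ on $Z$ that fixes a point $\xi$ and is proper on $Z\setminus\{\xi\}$.
\end{defn}

A parabolic flow is free on $Z\setminus\{\xi\}$, and $\phi_t\to\xi$ locally uniformly on this set as $|t|\to\infty$. In particular it is a parabolic group.

A {\it quasi-action} of a group $P$ on $\Gamma$ assigns to the elements of $P$ quasi-isometries of $\Gamma$ with uniform constants, so that the axioms of an action hold up to uniformly bounded error. It induces a uniformly quasi-M\"obius action on $Z$. Fix $o\in\Gamma$. If $p_j$ converges in $\Homeo(Z)$, then $p_jo$ is bounded. If $p_j$ collapses, then $p_jo\to\alpha$ and $p_j^{-1}o\to\beta$. Hence a parabolic quasi-action induces a parabolic group of homeomorphisms.

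\begin{lemma}[Zooming]\label{lem:zoom}
Let $z_j\ne y_j$ be points converging to $z\in Z$, let $r_j=d(z_j,y_j)$, and let $w\neq z$. After passing to a subsequence, there are $\gamma_j\in\Gamma$ and distinct points $a,b,c$ with $\gamma_j(z_j,y_j,w)\to(a,b,c)$. For any points $x_j$, along any subsequence,
\[ \gamma_jx_j\to a\iff d(x_j,z_j)/r_j\to0,\qquad \gamma_jx_j\to c\iff d(x_j,z_j)/r_j\to\infty. \]
For each $R$, the restrictions of $\gamma_j$ to $B(z_j,Rr_j)$ are uniformly quasisymmetric.
\end{lemma}

\begin{proof}
The $\gamma_j$ exist by cocompactness on triples. The cross-ratio $[x_j,y_j,z_j,w]$ tends to $0$, or to $\infty$, exactly when its image under $\gamma_j$ does, and this gives the two equivalences. So for large $j$ the ball $B(z_j,Rr_j)$ stays away from $w$, and its image stays away from $\gamma_jw$. On these sets, cross-ratios with fourth point $w$, respectively $\gamma_jw$, are comparable to ratios.
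\end{proof}

Taking $z_j=z$, we see that for each $z\in Z$ there are $\gamma_j\in\Gamma$ and $a\ne c$ with
\begin{equation}\label{eq:conical}
\gamma_jz\to a\quad\text{and}\quad \gamma_j\to c\ \text{ locally uniformly on } Z\setminus\{z\}.
\end{equation}

\subsection{Locally compact groups}

\begin{thm}\cite[Proposition 5.10]{CCMT}\label{thm:CCMT}
A non-amenable hyperbolic locally compact group has a maximal compact normal subgroup. The quotient is either totally disconnected, or a virtually connected simple Lie group acting geometrically on a rank-one symmetric space of non-compact type.
\end{thm}

\begin{lemma}[One-parameter subgroups]\label{lem:line}
Let a second countable locally compact group $H$ act continuously and properly on a locally compact metric space. If some orbit contains a connected set that is not relatively compact, then $H$ has a closed subgroup isomorphic to $\R$.
\end{lemma}

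\begin{proof}
The orbit is homeomorphic to $H/K$ with $K$ compact. If the identity component $H^\circ$ were compact, then $H$ would have a compact open subgroup. Its orbits in $H/K$ would be compact and open, and every connected set would lie in one of them. So $H^\circ$ is not compact. A non-compact connected locally compact group contains a closed copy of $\R$ \cite[\S4.13]{MZ}.
\end{proof}

\subsection{Conformal dimension}

A metric space is {\it Ahlfors $p$-regular} if it carries a measure giving mass comparable to $r^p$ to each ball whose radius $r$ is at most the diameter. The {\it (Ahlfors regular) conformal dimension} $Q$ of $Z$ is the infimum of the $p$ for which $Z$ has an admissible Ahlfors $p$-regular metric. We have $Q\ge n$. The infimum is attained for boundaries of rank-one symmetric spaces \cite{Pansu}.

Suppose that $d$ is a visual metric. Then each element of $\Gamma$ is bi-Lipschitz, and $Z$ is {\it approximately self-similar}: the rescaled balls $(B(z,r),d/r)$ with $r\le\diam Z$ are uniformly bi-Lipschitz to open subsets of $Z$. Cover $Z$ by the balls $D$ of radius $2^{-k}$ about a maximal $2^{-k}$-separated set. Given $d_0>0$, let $\Mod_p(k)$ be the infimum of $\sum_D\rho(D)^p$ over the weights $\rho\geq 0$ for which every path of diameter at least $d_0$ meets balls of total weight at least $1$. The next theorem is due to Keith--Kleiner and Carrasco Piaggio \cite{Carrasco}; see \cite[Section 2]{BoK}.

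\begin{thm}\label{thm:critical}
If $Z$ is path connected and $d_0$ is sufficiently small, then $Q$ is the infimum of the $p\ge1$ for which $\Mod_p(k)\to0$ as $k\to\infty$.
\end{thm}

Suppose instead that $d$ is Ahlfors $Q$-regular and that $Q>1$. Let $\mu$ be the Hausdorff $Q$-measure, and let $\cF$ be the space of continuous functions on $Z$ with an upper gradient in $L^Q(\mu)$. By Bonk--Kleiner \cite[Theorem 1.3]{BK05}, $Z$ is a Loewner space. It therefore supports a $(1,Q)$-Poincar\'e inequality \cite{HK}, and hence a $(1,p)$-Poincar\'e inequality for some $p<Q$ \cite{KZ}. We collect the known consequences that we need.

\begin{thm}\label{thm:analysis}
In this situation the following hold.
\begin{enumerate}
\item There are a measurable bundle $T^*$ of finite-dimensional normed spaces over $Z$ and a linear map $f\mapsto df$ from $\cF$ to the separable space $L^Q(T^*)$, so that $|df|$ is the minimal weak upper gradient of $f$. There is a countable $\mathbb Q$-subspace $\cF_0\subset\cF$ whose differentials are dense in almost every fiber. If $f_j\to f$ uniformly and $\|df_j\|_Q$ is bounded, then $f\in\cF$ and $df_j\to df$ weakly.
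\item If $f\in\cF$ is $0$ on one continuum and $1$ on another, both of diameter at least $\eps$, then $\|df\|_Q$ is bounded below by a positive constant depending only on $\eps$.
\item A $\theta$-quasi-M\"obius homeomorphism $g$ preserves $\cF$ and the class of $\mu$, and there is $K=K(\theta)$ with
\[ K^{-1}|df|^Q\mu\le g_*\bigl(|d(f\circ g)|^Q\mu\bigr)\le K|df|^Q\mu\qquad(f\in\cF). \]
\item There is $\Lambda\geq 1$ so that if such a map $g$ is $\eta$-quasisymmetric on a ball $\Lambda B$, then $\mu(gE)/\mu(gB)\le C(\mu(E)/\mu(B))^\kappa$ for all Borel sets $E\subset B$. Here $C,\kappa>0$ depend only on $\eta$, $\theta$ and $Z$.
\end{enumerate}
\end{thm}

Item (1) is Cheeger's differentiation theorem together with his reflexivity theorem \cite{Cheeger}. Item (2) is the Loewner property, and (3) is in \cite[Section 9]{HKST}. Item (4) follows from the reverse H\"older inequality of \cite[Theorem 7.11]{HK}. The proof of that inequality, by the $(1,p)$-Poincar\'e inequality and Gehring's lemma, uses the map only on a fixed multiple of $B$.

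\subsection{Horoballs}

For a proper length space $Y$, let $\mathcal C(Y)$ be $Y\times\R$ with the warped product metric $e^{-2t}d_Y^2+dt^2$. The distance from $(y,s)$ to $(z,t)$ is the distance from $(0,e^s)$ to $(d(y,z),e^t)$ in the upper half-plane model of $\Hy^2$. Up to a universal additive error it equals
\begin{equation}\label{eq:distance}
2\log\bigl(d(y,z)+\max\{e^s,e^t\}\bigr)-s-t.
\end{equation}
As in \cite[Sections 7 and 8]{BS}, it follows that $\mathcal C(Y)$ is hyperbolic with a universal constant and has boundary $Y\cup\{\infty\}$. The Gromov product based at $(x,0)$ satisfies
\begin{equation}\label{eq:sphere}
e^{-(y|z)}\asymp\hat d(y,z):=\frac{d(y,z)}{(1+d(x,y))(1+d(x,z))}\qquad(y,z\in Y).
\end{equation}
Note that $d$ and $\hat d$ have the same cross-ratios.

\begin{defn}[Space with a horoball]
Following \cite{GSWW}, a {\it space with a horoball over $Y$} is a length space obtained by attaching $Y\times[0,\infty)\subset\mathcal C(Y)$ to a proper length space along $Y\times\{0\}$.
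\end{defn}

The only property that we use is that the ball of radius $t/3$ about $(y,t)$ in such a space is isometric to the corresponding ball in $\mathcal C(Y)$.

\section{Parabolic flows}\label{sec:flows}

We first show that conjugates of a parabolic group cannot degenerate while moving some point a bounded amount.

\begin{lemma}[No collapse]\label{lem:nocollapse}
Let $P$ be parabolic at $\xi$, let $\gamma_j\in\Gamma$ satisfy $\gamma_j\xi\to\zeta$, and let $g_j\in\gamma_jP\gamma_j^{-1}$. Suppose that there are points $x_j$ so that $x_j$ and $g_jx_j$ stay in a compact subset of $Z\setminus\{\zeta\}$. Then a subsequence of $(g_j)$ converges in $\Homeo(Z)$.
\end{lemma}

\begin{proof}
The maps $g_j$ are uniformly quasi-M\"obius, so otherwise we may assume that they collapse, with points $\alpha$ and $\beta$. Since $g_j$ fixes $\gamma_j\xi$, one of $\alpha,\beta$ is $\zeta$. They are not both $\zeta$, since then $g_jx_j\to\zeta$. So $\alpha\ne\beta$.

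Choose disjoint closed neighborhoods $U$ of $\alpha$ and $V$ of $\beta$ that do not cover $Z$. Fix $j$ so large that $g=g_j$ satisfies $g(Z\setminus V)\subset U$ and $g^{-1}(Z\setminus U)\subset V$. Let $z\ne\gamma_j\xi$ lie outside $U\cup V$. Then $g^kz\in U$ and $g^{-k}z\in V$ for all $k\ge1$. Thus the positive powers of $g$ do not accumulate at the identity, so they have no convergent subsequence, and some subsequence collapses. Since $\gamma_jP\gamma_j^{-1}$ is parabolic, both $g^kz$ and $g^{-k}z$ tend to $\gamma_j\xi$ along this subsequence. This contradicts $U\cap V=\emptyset$.
\end{proof}

\begin{prop}[Convergence to a flow]\label{prop:flow}
If $\Homeo(Z)$ has a finitely generated parabolic subgroup, then $Z$ has a parabolic flow.
\end{prop}

\begin{proof}
Let $P$ be parabolic at $\xi$, with finite symmetric generating set $S$. Choose $\gamma_j$ as in \eqref{eq:conical} with $z=\xi$, so that $\gamma_j\xi\to a$ and $\gamma_j\to c$ off $\xi$. Put $P_j=\gamma_jP\gamma_j^{-1}$. Since $\Homeo(Z)$ is second countable, we may pass to a subsequence so that every accumulation point of a sequence $g_j\in P_j$ is also the limit of such a sequence. The set $H$ of these limits is a closed, uniformly quasi-M\"obius group fixing $a$.

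Let $E\subset Z\setminus\{a\}$ be compact. Approximating elements of $H$ by elements of the $P_j$ and applying Lemma~\ref{lem:nocollapse}, we find that $\{h\in H: hE\cap E\ne\emptyset\}$ is compact. Hence $H$ is locally compact and acts properly on $Z\setminus\{a\}$.

Now suppose that $E$ is a neighborhood of $c$, and fix $x\ne\xi$. For large $j$ we have $\gamma_jx\in E$ and $\gamma_j\xi\notin E$. The orbit $Px$ accumulates at $\xi$. So there is a path $1=p_0,p_1,\dots,p_{m+1}$ in the Cayley graph of $P$, depending on $j$, with $\gamma_jp_ix\in E$ for $i\le m$ and $\gamma_jp_{m+1}x\notin E$. By Lemma~\ref{lem:nocollapse}, the maps $g_{j,i}=\gamma_jp_i\gamma_j^{-1}$ with $i\le m$ form a relatively compact, hence equicontinuous, family.

The points $\gamma_jp_ix$ and $\gamma_jp_{i+1}x$ are the images under $g_{j,i}$ of $\gamma_jx$ and $\gamma_jsx$ for some $s\in S$, and the latter two points tend to $c$. Therefore the mesh of the chain $(\gamma_jp_ix)_i$ tends to $0$. A Hausdorff limit of these chains is a continuum in the orbit $Hc$ that contains $c$ and is not contained in the interior of $E$. The union of these continua over all $E$ is connected and is not relatively compact in $Z\setminus\{a\}$. By Lemma~\ref{lem:line}, $H$ has a closed subgroup isomorphic to $\R$, and this is a parabolic flow.
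\end{proof}

\section{Boundary structure}\label{sec:topology}

In this section $\phi$ is a parabolic flow on $Z$. A {\it conjugate flow} is a flow $\psi_t=\gamma\phi_{\pm t}\gamma^{-1}$ with $\gamma\in\Gamma$. If $\xi$ is its fixed point, then setting $\psi_\infty\equiv\xi$ extends $\psi$ continuously to $[0,\infty]\times(Z\setminus\{\xi\})$.

\begin{lemma}[Pushing]\label{lem:push}
Let $x\ne y$ be points of $Z$, and let $O$ be a non-empty open set. There are a conjugate flow $\psi$ with fixed point $\xi\in O$, and open sets $U\ni x$ and $V\ni y$, so that $\xi\notin U$ and $\psi_tU\cap V=\emptyset$ for all $t\in[0,\infty]$. In particular, $U$ is contractible in $Z\setminus V$.
\end{lemma}

\begin{proof}
By minimality some conjugate flow has its fixed point in $O\setminus\{x,y\}$. The orbit of $x$ is free, so after reversing time if necessary we have $\psi_tx\ne y$ for all $t\in[0,\infty]$. The sets $U$ and $V$ exist by compactness of $[0,\infty]$.
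\end{proof}

\begin{prop}[Contractibility]\label{prop:ENR}
The space $Z$ is a Euclidean neighborhood retract, and $Z\setminus\{z\}$ is contractible for every $z\in Z$.
\end{prop}

\begin{proof}
Fix $z$, and take $\gamma_j$, $a$ and $c$ as in \eqref{eq:conical}. Apply Lemma~\ref{lem:push} with $(x,y)=(a,c)$. If $W$ is an open neighborhood of $z$, then $\gamma_jz\in U$ and $\gamma_j(Z\setminus W)\subset V$ for large $j$. So $\gamma_j^{-1}U$ is a neighborhood of $z$ that is contractible in $W$. Thus $Z$ is locally contractible. Since it is compact and finite-dimensional, it is a Euclidean neighborhood retract.

Next apply the lemma with $(x,y)=(c,a)$. If $E\subset Z\setminus\{z\}$ is compact, then $\gamma_jE\subset U$ and $\gamma_jz\in V$ for large $j$. So $E$ is contractible in $Z\setminus\{z\}$. Hence $Z\setminus\{z\}$ is weakly contractible, and therefore contractible.
\end{proof}

\begin{prop}[Transitivity]\label{prop:transitive}
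The group $G$ generated by $\Gamma$ and $\phi$ is transitive on $Z$.
\end{prop}

\begin{proof}
Fix an orbit of $G$. Let $A$ be a compact subset of this orbit whose dimension $m$ is as large as possible. We show that $A$ has non-empty interior. Since $\Gamma$ acts minimally, this proves the proposition.

We use \v{C}ech cohomology with integer coefficients; see \cite[Chapter II]{BredonSheaf} for its relation to dimension. For $V\subset Z$ open, put
\[ h(V)=H^m(A,A\setminus V)=H_c^m(A\cap V). \]
Since $\dim A=m$, there is an open set $W$ with $h(W)\ne0$. Since $H_c^{m+1}$ vanishes on open subsets of $A$, the Mayer--Vietoris sequence shows that $h(W)$ is generated by the images of the groups $h(V)$, as $V$ ranges over any open cover of $W$. Hence the set
\[ \Sigma=\{z\in W:\ h(V)\to h(W)\text{ is non-zero for every open $V$ with } z\in V\subset W\} \]
is non-empty. It is closed in $W$ and contained in $A$.

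We claim that if $\psi$ is a conjugate flow, $z\in\Sigma$, and $\psi_tz\in W$ for $0\le t\le T$, then $\psi_Tz\in\Sigma$. Let $V$ be any open neighborhood of $z$ with $\psi_tV\subset W$ for $0\le t\le T$. The set $A'=\bigcup_{0\le t\le T}\psi_{-t}A$ is a compact subset of the orbit, so $\dim A'=m$. The restriction map $H_c^m(A'\cap V)\to h(V)$ is therefore onto. The maps
\[ \psi_{-t}:(A,A\setminus W)\to(A',A'\setminus V),\qquad 0\le t\le T, \]
form a homotopy of maps of compact pairs, so they all induce the same map $H_c^m(A'\cap V)\to h(W)$. For $t=0$ this map is the restriction followed by $h(V)\to h(W)$, so it is non-zero. For $t=T$ it factors through $h(\psi_TV)\to h(W)$. As $V$ can be arbitrarily small, the claim follows.

We now show that $\Sigma$ is open. Suppose that $z\in\Sigma$ is a limit of points $z_j\notin\Sigma$. For large $j$ there is a point $y_j\in\Sigma$ nearest to $z_j$. Apply Lemma~\ref{lem:zoom} with any $w\neq z$. Then $a$ has an open neighborhood $O$ that is disjoint from $\gamma_j\Sigma$ for all large $j$, and each neighborhood of $c$ contains $\gamma_j(Z\setminus W)$ for all large $j$. Let $\psi$ be given by Lemma~\ref{lem:push} for $(x,y)=(b,c)$ and this set $O$. For large $j$, the forward $\psi$-orbit of $\gamma_jy_j$ stays in $\gamma_jW$ and eventually enters $O$. So the forward orbit of $y_j$ under $\gamma_j^{-1}\psi\gamma_j$ stays in $W$ and leaves $\Sigma$, contrary to the claim.
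\end{proof}

\begin{thm}\label{thm:topology}
If $Z$ has a parabolic flow, then $n\geq 1$ and $Z$ is a homology $n$-manifold homotopy equivalent to $S^n$. If $n\le2$, then $Z$ is homeomorphic to $S^n$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:ENR}, $Z$ is path connected and the groups $H_k(Z,Z\setminus\{z\})\cong\widetilde H_k(Z)$ are finitely generated. By Proposition~\ref{prop:transitive}, $Z$ is topologically homogeneous. A theorem of Bredon \cite{Bredon} and Bryant \cite{Bryant} states that a homogeneous $n$-dimensional Euclidean neighborhood retract with finitely generated local homology groups is a homology $n$-manifold. So $Z$ is one, and by the isomorphism above it has the homology of $S^n$.

Homology manifolds of dimension at most $2$ are manifolds \cite[\S V.16]{BredonSheaf}, which settles the case $n\le2$. If $n\ge2$, write $Z$ as the union of two contractible sets $Z\setminus\{z\}$ and $Z\setminus\{z'\}$. Their intersection is path connected because $H_1(Z)=0$. Hence $Z$ is simply connected, and the Hurewicz and Whitehead theorems finish the proof.
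\end{proof}

\section{Conformal maps}\label{sec:conformal}

In this section $\phi$ is a parabolic flow with fixed point $\xi$, we assume that $n\ge2$, and $d$ is an admissible Ahlfors $Q$-regular metric, where $Q$ is the conformal dimension. Thus Theorem~\ref{thm:analysis} applies.

A {\it structure} is a measurable family $\sN$ of norms on the fibers of $T^*$ that is uniformly equivalent to $|\cdot|$. For a quasi-M\"obius homeomorphism $g$, define the structure $g\sN$ by
\begin{equation}\label{eq:push}
g_*\bigl(\sN(d(f\circ g))^Q\mu\bigr)=(g\sN)(df)^Q\mu\qquad(f\in\cF).
\end{equation}
This makes sense for the following reason. At almost every point, the $Q$th root of the density of the left side is a seminorm in $f\in\cF_0$, and by Theorem~\ref{thm:analysis}(3) it is comparable to $|df|$. So it defines a norm on the fiber. Applying the same estimate to $f-f_0$, with $f_0\in\cF_0$, gives \eqref{eq:push} for every $f\in\cF$.

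Formula \eqref{eq:push} defines an action on structures. For a measurable function $u\geq 0$ we have $\sN'\le u\sN$ if and only if $g\sN'\le(u\circ g^{-1})\,g\sN$. Therefore
\[ \sN:=\sup_{\gamma\in\Gamma}\gamma|\cdot| \]
is a $\Gamma$-invariant structure. Put $\cE(f)=\int\sN(df)^Q\,d\mu$ for $f\in\cF$, and $\cE(f)=\infty$ for all other continuous $f$. By Theorem~\ref{thm:analysis}(1) and convexity, $\cE$ is lower semicontinuous under uniform convergence. Hence
\[ \Conf=\{g\in\Homeo(Z):\ \cE(f\circ g)=\cE(f)\text{ for all continuous } f\} \]
is a closed subgroup of $\Homeo(Z)$. It contains the image of $\Gamma$.

\begin{lemma}[The conformal group]\label{lem:conf}
The group $\Conf$ is locally compact, the image of $\Gamma$ is a uniform lattice in it, and it has no non-trivial compact normal subgroup.
\end{lemma}

\begin{proof}
For disjoint closed sets $E$ and $F$, let $\capa(E,F)$ be the infimum of $\cE(f)$ over the $f$ with $f|_E=0$ and $f|_F=1$. This quantity is invariant under $\Conf$.

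Let $T$ be a compact set of distinct triples. We show that $\{g\in\Conf:gT\cap T\ne\emptyset\}$ is equicontinuous. If not, then since $Z$ is locally path connected there are $g_j$ in this set and continua $E_j$ converging to a point $z$, with $\diam g_jE_j$ bounded below. We may assume that there are triples $\tau_j\to\tau$ in $T$ with $g_j\tau_j\in T$. Two of the points of $\tau$ differ from $z$. By Proposition~\ref{prop:ENR} there is a continuum $F\subset Z\setminus\{z\}$ containing neighborhoods of both. Then $\diam g_jF$ is bounded below, and by Theorem~\ref{thm:analysis}(2) so is $\capa(g_jE_j,g_jF)=\capa(E_j,F)$. But $\capa(E_j,F)\to0$, as one sees by testing with truncated multiples of $\log d(z,\cdot)$; this uses $Q$-regularity and $Q>1$. This is a contradiction.

The set in question is closed and symmetric, so it is compact. Thus $\Conf$ is locally compact and acts properly on triples. Since $\Gamma$ acts properly discontinuously and cocompactly on triples, its image is a uniform lattice.

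Finally, suppose that $g\in\Conf$ and $gz\ne z$. Take $\gamma_j$ as in \eqref{eq:conical} and $y\notin\{z,g^{-1}z\}$. The maps $\gamma_jg\gamma_j^{-1}$ send $\gamma_jz\to a$ and $\gamma_jy\to c$ to points that both tend to $c$. So they have no convergent subsequence, and $g$ lies in no compact normal subgroup.
\end{proof}

The {\it defect} of a quasi-M\"obius homeomorphism $g$ is the least measurable function $\delta_g\ge0$ with $(g\sN)^Q\le(1+\delta_g)\sN^Q$. Defects are uniformly bounded on a uniformly quasi-M\"obius family. For $f\in\cF$ and $\gamma\in\Gamma$ we have
\begin{equation}\label{eq:defect}
\cE(f\circ g)\le\cE(f)+\int\delta_g\,\sN(df)^Q\,d\mu,\qquad \delta_{\gamma g\gamma^{-1}}=\delta_g\circ\gamma^{-1}.
\end{equation}

\begin{lemma}[Continuity of the defect]\label{lem:continuity}
The map $t\mapsto\delta_{\phi_t}$ is continuous from $\R$ to $L^1(\mu)$.
\end{lemma}

\begin{proof}
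We begin with a standard Baire category argument. Let $(T_t)$ be a uniformly bounded one-parameter group of operators on a separable seminormed space, and suppose that $t\mapsto\|T_tv-v'\|$ is lower semicontinuous for all $v,v'$. Given $v$ and $\eps>0$, countably many of the closed sets $\{t:\|T_tv-v'\|\le\eps\}$ cover $\R$, so one of them contains an interval. For $s,t$ in this interval, $\|T_{s-t}v-v\|\le2\eps\sup_u\|T_u\|$. Hence $t\mapsto T_tv$ is continuous.

This applies to $f\mapsto f\circ\phi_t$ on $(\cF,\cE^{1/Q})$. It also applies to the isometries $(\phi_t)_*$ of the space of finite signed measures that are absolutely continuous with respect to $\mu$, since total variation is lower semicontinuous under weak convergence. By the first case, $\sN(d(f\circ\phi_t))^Q\mu$ depends continuously on $t$ in total variation. By the second, so does its image $(\phi_t\sN)(df)^Q\mu$ under $\phi_t$.

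Let $t_j\to t$. Along a subsequence, $(\phi_{t_j}\sN)(df)\to(\phi_t\sN)(df)$ almost everywhere for every $f\in\cF_0$. The norms $\phi_{t_j}\sN$ are uniformly equivalent to $\sN$ and the fibers are finite-dimensional. So in almost every fiber these norms converge uniformly on the unit sphere. Thus $\delta_{\phi_{t_j}}\to\delta_{\phi_t}$ almost everywhere along the subsequence, and the lemma follows by bounded convergence.
\end{proof}

\begin{prop}[Conformal limits of the flow]\label{prop:connected}
The group $\Conf$ is not totally disconnected.
\end{prop}

\begin{proof}
Define uniformly bounded functions
\[ e_j=\int_0^2\bigl(\delta_{\phi_{s/j}}+\delta_{\phi_{-s/j}}\bigr)\,ds. \]
By Lemma~\ref{lem:continuity}, $\|e_j\|_1\to0$. Fix a closed ball not containing $\xi$. By the weak type inequality for the maximal function, this ball contains points $z_j$ with
\begin{equation}\label{eq:maximal}
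\sup_{r>0}\frac1{\mu(B(z_j,r))}\int_{B(z_j,r)}e_j\,d\mu\longrightarrow0.
\end{equation}
Let $y_j$ be a point of the arc $\{\phi_{s/j}z_j:0\le s\le1\}$ farthest from $z_j$. Then $r_j=d(z_j,y_j)$ is positive and tends to $0$. Pass to a subsequence along which $z_j$ converges, apply Lemma~\ref{lem:zoom} with $w=\xi$, and put
\[ g_{j,s}=\gamma_j\phi_{s/j}\gamma_j^{-1}. \]
For $0\le s\le1$ and large $j$, the points $g_{j,s}\gamma_jz_j$ stay in a compact subset of $Z\setminus\{c\}$. By Lemma~\ref{lem:nocollapse}, the maps $g_{j,s}$ with $0\le s\le1$ form a relatively compact family, and hence so do those with $|s|\le2$. Along a further subsequence, the paths $\{g_{j,s}:0\le s\le1\}$ converge to a continuum $\mathcal K\subset\Homeo(Z)$. It contains the identity and a map taking $a$ to $b$. We show that $\mathcal K\subset\Conf$.

Let $E\subset Z\setminus\{c\}$ be compact and let $\eps>0$. By Lemma~\ref{lem:zoom} there is $R$ so that $\gamma_j^{-1}E\subset B_j:=B(z_j,Rr_j)$ for large $j$, and the $\gamma_j$ are uniformly quasisymmetric on $\Lambda B_j$. By \eqref{eq:maximal}, the proportion of $B_j$ on which $e_j>\eps$ tends to $0$. Theorem~\ref{thm:analysis}(4) then gives $\mu(E\cap\{e_j\circ\gamma_j^{-1}>\eps\})\to0$. So $e_j\circ\gamma_j^{-1}\to0$ in $L^1(\mu)$. By \eqref{eq:defect} and Fubini's theorem, this says that
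\[ \int_0^2\Delta_j(s)\,ds\to0,\qquad\text{where }\ \Delta_j(s)=\|\delta_{g_{j,s}}\|_1+\|\delta_{g_{j,-s}}\|_1 . \]

Let $g=\lim g_{j,s_j}$ be a point of $\mathcal K$, where $s_j\in[0,1]$. We can choose $u_j\in[0,1]$ with $\Delta_j(u_j)+\Delta_j(u_j+s_j)\to0$. Along a subsequence, $g_{j,u_j}\to h$ and $g_{j,u_j+s_j}\to h'$. By \eqref{eq:defect}, dominated convergence and the lower semicontinuity of $\cE$, we have $\cE(f\circ h^{\pm1})\le\cE(f)$ for all $f$. So $h\in\Conf$, and likewise $h'\in\Conf$. Thus $g=h'h^{-1}\in\Conf$.
\end{proof}

\begin{thm}\label{thm:rigidity}
If $Z$ has a parabolic flow, and either $n=1$ or the conformal dimension of $Z$ is attained, then $\Gamma$ acts geometrically on a rank-one symmetric space.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:topology} we have $n\ge1$. If $n=1$, then $Z$ is a circle, and $\Gamma$ acts geometrically on $\Hy^2$ by \cite{Tukia88,Gabai,CJ}. Let $n\ge2$. The kernel of $\Gamma\to\Conf$ is finite. So by Lemma~\ref{lem:conf}, $\Conf$ is a non-amenable hyperbolic locally compact group with no non-trivial compact normal subgroup. By Proposition~\ref{prop:connected} and Theorem~\ref{thm:CCMT}, it acts geometrically on a rank-one symmetric space. Hence so does $\Gamma$.
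\end{proof}

\section{Limits of horoballs}\label{sec:horoballs}

Let $Y$ be a proper length space that is ruled by orbits, with constant $C\geq 1$. Let $\Gamma$ be a finitely generated group quasi-isometric to a space $X$ with a horoball over $Y$. Let $\cT$ be the set of complete pointed Gromov--Hausdorff limits of sequences $(Y,e^{-t_j}d,y_j)$ with $t_j\to\infty$. It is closed under rescaling, change of base point, and limits. The second part of the next lemma is proved by the argument of \cite[Theorem 4.1]{GSWW}.

\begin{lemma}[Limit spaces]\label{lem:limits}
The set $\cT$ is non-empty and compact, and its members are geodesic and uniformly doubling. Moreover:
\begin{enumerate}
\item every point $x$ of a space $M\in\cT$ is the initial point of a $C$-bi-Lipschitz ray in $\Isom(M)x$;
\item $\Gamma$ is a non-elementary hyperbolic group, and there is $\theta$ so that every $M\in\cT$ is $\theta$-quasi-M\"obius to the complement of a point in $Z=\p\Gamma$; and
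\item $Z$ has a parabolic flow.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $X$ is quasi-isometric to $\Gamma$, there is $R_0$ so that the size of an $R_0$-separated subset of an $R$-ball in $X$ is bounded in terms of $R$. Apply this in $Y\times\{t\}$ and use \eqref{eq:distance}. We find $\lambda$ so that, for all large $t$, the $\lambda e^t$-separated subsets of balls of radius $2\lambda e^t$ in $Y$ have uniformly bounded size. So $Y$ is doubling above some scale, and the first assertion follows from Gromov's compactness theorem.

Let $(M,x)$ be the limit of $(Y,e^{-t_j}d,y_j)$. The given quasi-geodesic rays from $y_j$ subconverge to a $C$-bi-Lipschitz ray from $x$. Isometries of $Y$ that move $y_j$ by $O(e^{t_j})$ subconverge to isometries of $M$. This proves (1).

By the exact formula for distances in a warped product, the pointed spaces $(X,(y_j,t_j))$ converge to $(\mathcal C(M),(x,0))$. Compose a fixed quasi-isometry $X\to\Gamma$ with left translations so that $(y_j,t_j)$ goes to the identity, and take an ultralimit. The result is a quasi-isometry $\mathcal C(M)\to\Gamma$ whose constants do not depend on $M$. Hence $\Gamma$ is hyperbolic with infinite boundary, and (2) follows from \eqref{eq:sphere}.

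By (1) and Lemma~\ref{lem:line}, $\Isom(M)$ has a closed subgroup isomorphic to $\R$. It acts properly on $M$, and (2) turns it into a parabolic flow on $Z$.
\end{proof}

In particular $Z$ is path connected. As before, $Q$ denotes its conformal dimension. We estimate the size of the spaces in $\cT$ from both sides. The upper bound is a version of Pansu's length--volume argument \cite{Pansu}, with Haar measure supplying the family of curves.

\begin{lemma}[Upper bound]\label{lem:upper}
Every ball in a space $M\in\cT$ has upper box dimension at most $Q$.
\end{lemma}

\begin{proof}
By rescaling, it suffices to treat a ball $B(x_0,1)$. Put $\Omega=B(x_0,C+3)$. Let $\varrho$ be an admissible Ahlfors $p$-regular metric on $Z$, transported to $M$. On bounded subsets of $M$ it is quasisymmetrically equivalent to the metric of $M$. For $0<r<1$ put $\omega(y)=\diam_\varrho B(y,r)$. In what follows, implied constants do not depend on $r$ or on the orbit under consideration. By quasisymmetry, $\omega(y)\asymp\omega(y')$ for $y,y'\in\Omega$ with $d(y,y')\le r$, and $B(y,r/2)$ contains a $\varrho$-ball of radius comparable to $\omega(y)$. Hence
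\begin{equation}\label{eq:packing}
\sum_{y\in S}\omega(y)^p\lesssim1\quad\text{for every $r$-separated set } S\subset\Omega.
\end{equation}

Let $H=\Isom(M)$, let $x\in B(x_0,1)$, and let $S_O$ be a maximal $r$-separated subset of $O\cap\Omega$, where $O=Hx$. Normalize the left Haar measure $\nu$ of $H$ so that $V=\{h:d(hx,x)\le1\}$ has measure $1$. By Lemma~\ref{lem:limits}(1) there is a chain of $\lesssim1/r$ points in $O\cap\overline B(x,C)$, with steps less than $r$, whose endpoints are at least $1/C$ apart. For each $h\in V$, the image of this chain lies in $\Omega$, and the sum of $\omega$ over the image is $\gtrsim1$. Integrating over $V$, we find a point $y$ of the chain with $\int_V\omega(hy)\,d\nu\gtrsim r$.

The number $v(s)=\nu\{h:hy\in B(z,s)\}$ is the same for all $z\in O$. By Jensen's inequality,
\[ r^p\lesssim\int_V\omega(hy)^p\,d\nu\lesssim v(r)\sum_{z\in S_O}\omega(z)^p. \]
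Since $M$ is doubling, we also have
\[ v(r)\,\#S_O\lesssim v(r/2)\,\#S_O\le\nu\{h:d(hx,x)\le2C+5\}\lesssim1. \]
Therefore $r^p\,\#S_O\lesssim\sum_{z\in S_O}\omega(z)^p$.

Sum this inequality over a maximal family of orbits that meet $B(x_0,1)$ and are pairwise at distance at least $r$. The union $S$ of the sets $S_O$ is $r$-separated, so $\#S\lesssim r^{-p}$ by \eqref{eq:packing}. Every point of $B(x_0,1)$ is within $r$ of one of these orbits, hence within $2r$ of $S$. Since $p$ can be arbitrarily close to $Q$, the lemma follows.
\end{proof}

The lower bound holds for any hyperbolic group with path connected boundary and $Q>1$. Its proof iterates a cover by balls of different sizes, an idea used by Eriksson-Bique \cite{EB} to compare conformal dimensions. Write $\cH^Q_\infty(E)$ for the infimum of $\sum(\diam A_i)^Q$ over countable covers of $E$.

\begin{lemma}[Lower bound]\label{lem:lower}
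Suppose that $Q>1$, and give $Z$ a visual metric. For each ball $U\subset Z$ and each $\eta$ there is $c_0>0$ so that every $\eta$-quasisymmetric embedding $F$ of $U$ in a metric space satisfies $\cH_\infty^Q(FU)\ge c_0(\diam FU)^Q$.
\end{lemma}

\begin{proof}
We may assume that $\diam FU=1$. Let $E\subset U$ be a compact set with non-empty interior. Finitely many $\Gamma$-translates of its interior cover $Z$. Together with approximate self-similarity, this gives $L\geq 1$ and $r_0>0$ so that every ball $B$ of radius $r\le r_0$ has an $L$-bi-Lipschitz embedding $h_B:(B,d/r)\to(E,d)$.

Suppose that $\cH^Q_\infty(FU)<c_0$. Then $E$ is covered by finitely many non-empty open sets $A_i\subset U$ with $\sum\ell_i^Q<c_0$, where $\ell_i=\diam FA_i$. Put $s_i=\diam A_i>0$. If $c_0$ is small, then $3Ls_i<1/20$ by quasisymmetry.

Let $B$ be a ball of radius $r\le r_0$. For each $i$ such that $A_i$ meets $h_B(\frac34B)$, choose $z_i\in\frac34B\cap h_B^{-1}A_i$, and call $B_i=B(z_i,3Lrs_i)$ a {\it child} of $B$. Then
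\[ h_B^{-1}A_i\subset\tfrac12B_i,\qquad 5B_i\subset B,\qquad \diam Fh_B(5B_i)\le C_1\ell_i, \]
where $C_1$ depends only on $L$ and $\eta$.

Say that a path {\it crosses} $B$ if it meets both $\frac12B$ and $Z\setminus B$. Such a path has a subpath in $\frac34B$ of diameter at least $r/5$. The image of this subpath under $Fh_B$ has diameter at least some $c_1=c_1(U,\eta)>0$. The subpath is covered by the children that it crosses. By the $5r$-covering lemma, some pairwise disjoint ones among these have the property that the balls $5B_i$ cover the subpath. Give $B_i$ the weight $\rho_i=C_1\ell_i/c_1$. Since the subpath is connected, we conclude:
\begin{equation}\label{eq:cross}
\text{a path crossing $B$ crosses pairwise disjoint children of total weight at least $1$.}
\end{equation}
If $c_0$ is small in terms of $U$ and $\eta$, then $\sum\rho_i^Q<1/2$. The sum is finite, so $\sum\rho_i^p<1/2$ for some $p\in(1,Q)$.

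Let $d_0$ be as in Theorem~\ref{thm:critical}. Choose finitely many balls of one radius less than $\min\{r_0,d_0/2\}$ whose halves cover $Z$. Every path of diameter at least $d_0$ crosses one of them. Form their children, the children of those, and so on. Give each descendant the product of the weights along its line of descent. The sum of the $p$th powers of these products over generation $m$ is $O(2^{-m})$.

For large $k$, stop each line of descent at the first ball of radius at most $2^{-k}$, and call that ball {\it terminal}. There are only finitely many $s_i$, so the terminal balls have radius comparable to $2^{-k}$, and their generations tend to infinity uniformly as $k\to\infty$. So the sum of the $p$th powers of their weights tends to $0$. By \eqref{eq:cross} and induction, every path of diameter at least $d_0$ crosses pairwise disjoint terminal balls of total weight at least $1$.

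For each ball $D$ of the cover defining $\Mod_p(k)$, let $\rho(D)$ be the largest weight of a terminal ball meeting $D$, or $0$ if there is none. Each terminal ball meets boundedly many $D$, so $\sum\rho(D)^p\to0$. Each $D$ meets boundedly many members of any disjoint family of terminal balls. So a fixed multiple of $\rho$ competes in the definition of $\Mod_p(k)$. Hence $\Mod_p(k)\to0$ with $p<Q$, contrary to Theorem~\ref{thm:critical}.
\end{proof}

\begin{prop}[Attainment]\label{prop:attained}
If $Q>1$, then some member of $\cT$ is Ahlfors $Q$-regular, and the conformal dimension of $Z$ is attained.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:content}
\cH_\infty^Q(B(x,r))\gtrsim r^Q\quad\text{uniformly over } (M,x)\in\cT\text{ and } r>0.
\end{equation}
By rescaling we may take $r=1$. Suppose that the left side tends to $0$ for a sequence $(M_j,x_j)$. Let $F_j:Z\setminus\{\xi_j\}\to M_j$ be uniformly quasi-M\"obius homeomorphisms, and choose $y_j\in M_j$ with $d(x_j,y_j)=1$. After precomposing with elements of $\Gamma$ and passing to a subsequence, $(F_j^{-1}x_j,F_j^{-1}y_j,\xi_j)$ converges to a distinct triple $(a,b,c)$. Letting the fourth point of a cross-ratio tend to $\xi_j$, we see that on each compact subset of $Z\setminus\{c\}$ the $F_j$ are eventually uniformly quasisymmetric. So there is a ball $U$ about $a$ such that, for large $j$, the set $F_jU$ lies in $B(x_j,1)$ and has diameter bounded below. This contradicts Lemma~\ref{lem:lower} and proves \eqref{eq:content}.

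Next, for each $R\ge1$ there is $(M_R,x_R)\in\cT$ so that every $1/R$-separated subset of $B(x_R,1)$ has at most $2(4R)^Q$ points. Otherwise every ball of every radius $r$ in a member of $\cT$ contains more than $2(4R)^Q$ points that are $r/R$-separated. Start with a unit ball, repeat inside the balls of radius $r/(4R)$ about the points obtained, and continue. After $k$ steps we have more than $2^k(4R)^{kQ}$ points that are $(4R)^{-k}$-separated and lie in a ball of radius $2$. This contradicts Lemma~\ref{lem:upper}.

Put mass $R^{-Q}$ at each point of a maximal $1/R$-separated subset of $B(x_R,1)$, and let $R\to\infty$ along a subsequence. We obtain $(M,x)\in\cT$ and a finite measure $\sigma$ on $M$. By \eqref{eq:content},
\begin{equation}\label{eq:lowerreg}
\sigma(B(y,r))\gtrsim r^Q\quad\text{whenever } d(x,y)+r\le1.
\end{equation}
For $A>0$, let $E$ be the set of $y\in B(x,1/2)$ with $\sigma(B(y,r))\le Ar^Q$ for all $r>0$. By the $5r$-covering lemma, $\cH^Q_\infty(B(x,1/2)\setminus E)\le10^Q\sigma(M)/A$. By \eqref{eq:content} we can fix $A$ so that $\cH_\infty^Q(E)>0$. Then for each $r>0$ the set $E$ contains $\gtrsim r^{-Q}$ points that are $4r$-separated.

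Suppose that, for some $\eps\in(0,1/4)$, every ball $B(y,r)$ with $y\in E$ and $r<\eps$ contains a point at distance at least $2\eps r$ from $E$. Apply this to the $4r$-separated points, and apply \eqref{eq:lowerreg} to the disjoint balls of radius $\eps r$ about the resulting points. We find that the sets $\{z:\eps r\le d(z,E)\le2r\}$ have $\sigma$-measure bounded below as $r\to0$. Infinitely many of these sets are pairwise disjoint, which is impossible because $\sigma$ is finite.

So there are $y_j\in E$ and $r_j<1/j$ such that every point of $B(y_j,r_j)$ is within $2r_j/j$ of $E$. Put $s_j=r_j/\sqrt j$. A subsequence of $(M,d/s_j,\sigma/s_j^Q,y_j)$ converges to a space $(M',x')\in\cT$ with a measure $\sigma'$. Every point of $M'$ is a limit of points of $E$. By the definition of $E$ and \eqref{eq:lowerreg}, the space $M'$ is Ahlfors $Q$-regular.

Finally, the function $\hat d$ of \eqref{eq:sphere} is comparable to a metric on $M'\cup\{\infty\}$ \cite[Section 2]{BK02}. The measure $(1+d(x',\cdot))^{-2Q}\sigma'$ shows that this metric is Ahlfors $Q$-regular. By Lemma~\ref{lem:limits}(2), the resulting compact space is quasi-M\"obius, hence quasisymmetric, to $Z$.
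\end{proof}

We can now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The quasi-action induces a finitely generated parabolic subgroup of $\Homeo(Z)$. By Proposition~\ref{prop:flow}, $Z$ has a parabolic flow. Item (1) follows from Proposition~\ref{prop:ENR} and Theorem~\ref{thm:topology}. Item (2) follows from Proposition~\ref{prop:transitive}, since every quasi-M\"obius homeomorphism of $Z$ is induced by a quasi-isometry of $\Gamma$ \cite{BS}. In (3), one direction is Theorem~\ref{thm:rigidity} and the other is \cite{Pansu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:horoball}]
By Lemma~\ref{lem:limits}, $\Gamma$ is a non-elementary hyperbolic group and $Z$ has a parabolic flow, so $n\ge1$. If $n\ge2$, then $Q\ge2$, and the conformal dimension is attained by Proposition~\ref{prop:attained}. Thus Theorem~\ref{thm:rigidity} applies in all cases.
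\end{proof}

\end{document}
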